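\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\hit}{\mathsf{t}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sv}{\mathsf{s}}
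\newcommand{\sd}{\mathsf{d}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\Bad}{\mathrm{Bad}}

\begin{document}
\title[]{Non-existence of exceptional times for bigeodesics in dynamical exponential last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exponential last passage percolation almost surely has no non-trivial bi-infinite geodesics (bigeodesics). Bhatia asked whether they appear at exceptional times when the weights are resampled at rate one. He showed that, with probability $\Omega(1/\log n)$, a non-trivial geodesic of length $n$ has its midpoint at the origin at some time in $[0,1]$. We prove that there are almost surely no exceptional times, whatever the direction of the bigeodesic. We also prove that $1/\log n$ is the true order of the above probability. More generally, for a time interval of length $\tau\geq n^{-1/3+\kappa}$, the probability is $\Theta(\min\{1,\tau/\log n\})$. The proof bounds a capacity using a multiscale test function.
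\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Exponential last passage percolation (LPP) is a random geometry on $\ZZ^2$ built from i.i.d.\ $\exp(1)$ vertex weights. The geodesic $\Gamma_p^q$ is the up-right path from $p$ to $q$ that collects the most weight, and a bigeodesic is a bi-infinite up-right path all of whose finite portions are geodesics. Horizontal and vertical lines are bigeodesics for want of competitors, and are called trivial. By theorems of Basu, Hoffman and Sly \cite{BHS22} and of Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS20}, there are almost surely no others.

An almost sure property can fail at random times once the environment is allowed to evolve. This phenomenon was introduced to percolation in \cite{HPS97}. Critical percolation on the triangular lattice has no infinite cluster, yet under independent resampling one appears on a set of times of Hausdorff dimension $31/36$ \cite{SS10,GPS10}. Geodesics are also very sensitive to resampling: a geodesic of length $n$ loses its shape on the time scale $n^{-1/3}$ (see \cite{GH24,ADS24}, and \cite{AHT26} for noise sensitivity of passage times). So let every weight be resampled at rate one, write $\Gamma_p^{q,t}$ for the geodesic at time $t$, and let $\scT$ be the set of times at which a non-trivial bigeodesic exists. Bhatia posed the following question.

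\begin{question}[{\cite[Question 2]{Bha25a}}]
\label{que:main}
Is $\scT$ non-empty in dynamical exponential LPP, and if so, how large is it?
\end{question}

Previous work places the model at the boundary between the two possible answers. Let $\phi(x,y)=x+y$, $\psi(x,y)=x-y$ and $\ell_{n,\varepsilon}^\theta=\{p:\phi(p)=n,\ |\psi(p)-\theta n|\leq\varepsilon|n|\}$, and set
\[
P_n(\tau)=\PP\bigl(\0\in\Gamma_p^{q,t}\text{ for some }t\in[0,\tau],\ p\in\ell_{-n,\varepsilon}^\theta,\ q\in\ell_{n,\varepsilon}^\theta\bigr).
\]
The main result of \cite{Bha25a} (Theorem 3 there) is that for fixed $\theta\in(-1,1)$ and $\varepsilon>0$, and all large $n$,
\begin{equation}
\label{eq:bhatia}
P_n(1)\geq c/\log n.
\end{equation}
That paper asks whether the right side can be replaced by a constant (Question 18), and conjectures that $\scT$ has dimension zero (Conjecture 4). Upper bounds have so far been obtained for a dynamical Brownian LPP. In that model, Bhatia proved $\dim\scT\leq1/2$ in \cite{Bha25b}. In \cite{Bha26} he proved that $\scT$ has zero Hausdorff measure for a subpolynomial gauge, and that no time admits a bigeodesic in a given deterministic direction. The estimates of \cite{Bha26} lose a factor $\exp\{C(\log\log n)^2\}$, and the existence of exceptional times with random directions is left open there.

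\subsection{Main results}
Our first result answers Question \ref{que:main}.

\begin{theorem}
\label{thm:none}
In dynamical exponential LPP, $\scT=\emptyset$ almost surely.
\end{theorem}

In particular, \cite[Conjecture 4]{Bha25a} holds for exponential LPP. Our second result upgrades \eqref{eq:bhatia} to a two-sided estimate, and so answers \cite[Question 18]{Bha25a} in the negative.

\begin{theorem}
\label{thm:sharp}
Fix $\theta\in(-1,1)$ and $\varepsilon>0$ with $|\theta|+\varepsilon<1$, and fix $\kappa\in(0,1/3)$. There are constants $C,c>0$ such that for all large $n$ and all $\tau\geq n^{-1/3+\kappa}$,
\[
c\min\Bigl\{1,\frac{\tau}{\log n}\Bigr\}\leq P_n(\tau)\leq C\min\Bigl\{1,\frac{\tau}{\log n}\Bigr\}.
\]
In particular, $P_n(1)=\Theta(1/\log n)$.
\end{theorem}

The condition $|\theta|+\varepsilon<1$ keeps the segments away from the axes, along which trivial geodesics pass through $\0$ at all times. The new content of Theorem \ref{thm:sharp} is the upper bound. The lower bound is a short deduction from \eqref{eq:bhatia}, which is used nowhere else.

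\paragraph{\textbf{Notational comments}} We write $|z|$ for the $\ell^1$ norm, $e_1,e_2$ for the coordinate vectors, and $\leq$ for the coordinatewise order. The slope of $(x,y)$ is $x/y$. We set $g(x,y)=(\sqrt x+\sqrt y)^2$ and $\chi(s)=\min\{1,(2-s)^+\}$. The positive constants $C,c$ may change from line to line, and may depend on the fixed parameters $M$ and $\kappa$.

\section{Model definitions and background}
\label{sec:model}

\subsection{Dynamical exponential last passage percolation}
Let $\omega=\{\omega_z\}_{z\in\ZZ^2}$ be i.i.d.\ $\exp(1)$ variables. For $p\leq q$, the passage time $T_p^q$ is the maximum of $\sum_{z\in\gamma}\omega_z$ over up-right paths $\gamma$ from $p$ to $q$, and $\Gamma_p^q$ is the maximiser. The stationary process $\{\omega^t\}_{t\in\RR}$ is obtained by giving each vertex an independent rate one Poisson clock and redrawing its weight at each ring. A finite box sees only countably many configurations, so almost surely geodesics are unique at all times.

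\subsection{Hitting probabilities and the Dirichlet form}
Fix a finite set $\Lambda\subseteq\ZZ^2$, and consider the dynamics in which only the clocks in $\Lambda$ ring. For events that depend only on the weights in $\Lambda$, this is the same as the full dynamics. The generator $\cL=\sum_{z\in\Lambda}(\EE_z-1)$, where $\EE_z$ integrates out $\omega_z$, is bounded and self-adjoint. The Dirichlet form is
\[
\cE(f)=-\EE[f\,\cL f]=\sum_{z\in\Lambda}\EE\,\Var_z(f).
\]
Let $\nabla$ be the gradient in the coordinates in $\Lambda$. For a Lipschitz function $f$ and an event $\cA$,
\begin{equation}
\label{eq:poincare}
\cE(f)\leq4\,\EE\|\nabla f\|_2^2,\qquad\cE(\ind_{\cA})\leq|\Lambda|\,\PP(\cA).
\end{equation}
The first bound is the Poincar\'e inequality for the exponential law \cite{BL97}. Write $\hit_{\cA}=\inf\{t\geq0:\omega^t\in\cA\}$. The next lemma is classical potential theory (see \cite{FOT11}), and we include its proof.

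\begin{lemma}
\label{lem:cap}
Let $\tau>0$.
\begin{enumerate}
\item If $f\in L^2$ and $f\geq1$ on $\cA$, then $\PP(\hit_{\cA}\leq\tau)\leq e\,\EE e^{-\hit_{\cA}/\tau}\leq e\,(\EE f^2+\tau\cE(f))$.
\item If $\cA$ depends only on the weights in $\Lambda$, then $\PP(\hit_{\cA}>\tau)\leq\exp(-\tau\,\EE e^{-\hit_{\cA}}/3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u(\omega)=\EE[e^{-\hit_{\cA}/\tau}\mid\omega^0=\omega]$. The function $(1-\tau\cL)u$ vanishes off $\cA$. On $\cA$ it is non-negative, and $u=1$ there. Hence
\[
\EE u=\EE[(1-\tau\cL)u]=\EE[u\,(1-\tau\cL)u]\leq\EE[f\,(1-\tau\cL)u].
\]
By the Cauchy--Schwarz inequality for the form $\EE[f\,(1-\tau\cL)u]$, the right side is at most $(\EE f^2+\tau\cE(f))^{1/2}(\EE u)^{1/2}$. This proves (1).

For (2), put $a=\EE e^{-\hit_{\cA}}\leq1$, and let $h$ be a function of the weights in $\Lambda$ that vanishes on $\cA$. The Efron--Stein inequality gives $\Var(h)\leq\cE(h)$. If $\EE h\neq0$, then (1) with $f=1-h/\EE h$ and $\tau=1$ gives $a(\EE h)^2\leq2\cE(h)$. Thus $a\,\EE h^2\leq3\cE(h)$ in every case. So the semigroup killed on $\cA$ has $L^2$ norm at most $e^{-a\tau/3}$ at time $\tau$.
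\end{proof}

\section{Last passage percolation preliminaries}
\label{sec:prelim}

\subsection{Levels and crossings}
The set $\ZZ\times\{b\}$ is called level $b$. A path crosses level $b$ at $v$ if $v$ is on that level and the path takes the step from $v-e_2$ to $v$. For $u\leq v$ on different levels, put
\[
G(u,v)=T_u^{v-e_2}.
\]
Then $G(u,v)=\max_z[G(u,z)+G(z,v)]$, where $z$ runs over the points of any intermediate level with $u\leq z\leq v$. The \emph{half-turn} $\omega_{(x,y)}\mapsto\omega_{(-x,-1-y)}$ preserves the law of $\omega$ and turns $G(u,v)$ into $G(-v,-u)$. Suppose $u\leq u'\leq v\leq v'$, with $u,u'$ on one level and $v,v'$ on a higher one. Switching two paths at a common vertex gives the crossing inequality
\begin{equation}
\label{eq:cross}
G(u,v)+G(u',v')\geq G(u,v')+G(u',v).
\end{equation}

\subsection{Transversal fluctuation estimates}
\begin{proposition}[{\cite[Theorem 11.1]{BSS14}, \cite[Proposition C.9]{BGZ21}}]
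\label{prop:tf}
Fix $M>1$. If $p\leq q$, $|q-p|=2n$ and $q-p$ has slope in $[M^{-1},M]$, then the probability that $\Gamma_p^q$ leaves the $sn^{2/3}$-neighbourhood of the segment from $p$ to $q$ is at most $Ce^{-cs^3}$.
\end{proposition}

\subsection{Passage time estimates}
\begin{proposition}[{\cite[Theorem 2]{LR10}, \cite[Theorem 4.2]{BGZ21}}]
\label{prop:segments}
Fix $M>1$ and let $h$ be large. Let $I,I'$ be anti-diagonal segments of length at most $Mh^{2/3}$, whose midpoints differ by a vector in $\RR_+^2$ with slope in $[M^{-1},M]$ and norm in $[h/M,Mh]$. Then for $s>0$,
\[
\PP\Bigl(\max_{u\in I,\,v\in I'}|T_u^v-g(v-u)|\geq sh^{1/3}\Bigr)\leq Ce^{-cs}.
\]
\end{proposition}

The same bound holds for horizontal segments. To see this, move each endpoint a distance of order $h^{2/3}$, parallel to the vector joining the midpoints, so that the endpoints land on two anti-diagonal segments. Move them inwards for the lower tail and outwards for the upper tail, and use superadditivity. There are $O(h^{2/3})$ connecting passage times. By the one-point case of the proposition, they have exponential tails on the scale $h^{2/9}$, so a union bound disposes of them.

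We also need a rougher estimate that is uniform in the slope. It is a standard fact about Gaussian matrices.

\begin{lemma}
\label{lem:uniform}
For all $u\leq v$ and $s>0$, we have $\EE T_u^v\leq g(v-u+(1,1))$ and
\[
\PP\bigl(|T_u^v-g(v-u)|\geq s(1+|v-u|)^{1/2}\bigr)\leq Ce^{-cs}.
\]
\end{lemma}
\begin{proof}
Write $v-u+(1,1)=(m,m')$, and assume by symmetry that $m\geq m'$. The bound on the mean follows from superadditivity and the shape theorem \cite{Ros81}. By \cite[Proposition 1.4]{Joh00}, $\sqrt{T_u^v}$ has the law of the norm of an $m\times m'$ standard complex Gaussian matrix. It therefore has Gaussian tails around its mean, uniformly in $m,m'$.

By \cite{DE02}, this norm has the law of the norm of an $m'\times m'$ bidiagonal matrix. Its entries are independent, and their squares are Gamma variables with shapes $m,m-1,\dots$ on the diagonal and $m'-1,m'-2,\dots$ next to it. The square root of a Gamma variable of shape $a$ has mean at least $\sqrt a-1$. Testing the matrix on the unit vector that is constant on the first $\lceil\sqrt{m'}\rceil$ coordinates gives $\EE\sqrt{T_u^v}\geq\sqrt m+\sqrt{m'}-5$. Hence $\PP(|\sqrt{T_u^v}-\sqrt{g(v-u)}|\geq s)\leq Ce^{-cs^2}$, which implies the claim.
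\end{proof}

\subsection{Busemann functions and queues}
\label{sec:queues}
Let $\sa$ and $\sv$ be sequences indexed by $\ZZ$, the arrivals and services of a stable queue. Its state $V$ and its outputs $\sd=\sD(\sa,\sv)$ and $\sr=\sR(\sa,\sv)$ satisfy
\begin{equation}
\label{eq:queue}
V_k=\sv_k+(V_{k-1}-\sa_k)^+,\qquad\sd_k=\sv_k+(\sa_k-V_{k-1})^+,\qquad\sr_k=\min\{\sa_k,V_{k-1}\}.
\end{equation}
Here $V$ is the minimal solution of the first recursion, so $V_k$ depends only on the inputs with indices at most $k$. It follows directly from \eqref{eq:queue} that
\begin{equation}
\label{eq:conserve}
\sd_k-\sa_k=\sv_k-\sr_k=V_k-V_{k-1},\qquad V_{k-1}=\sr_k+(V_k-\sd_k)^+.
\end{equation}
By a \emph{line of mean $\mu$} we mean an i.i.d.\ sequence of exponential variables of mean $\mu$. The following facts are taken from Fan and Sepp\"al\"ainen.

\begin{proposition}[{\cite[Sections 2--4 and Appendix B]{FS20}}]
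\label{prop:FS}
\leavevmode
\begin{enumerate}
\item Let $\sa,\sv$ be independent lines of means $\mu'>\mu$. Then $\sd,\sr$ are independent lines of means $\mu',\mu$. Moreover, $V_0$ is exponential with rate $1/\mu-1/\mu'$, and is independent of $\{\sd_k,\sr_k\}_{k\leq0}$.
\item If $X$ is a further independent line of mean larger than $\mu'$, then $\sD(\sD(X,\sa),\sv)=\sD(\sD(X,\sr),\sd)$.
\item Fix $\mu>1$ and let $v_n/n\to(1,(\mu-1)^2)$. The limits
\[
H^\mu(u)=\lim_n[G(u,v_n)-G(\0,v_n)],\qquad\widetilde H^\mu(u)=\lim_n[G(-v_n,u)-G(-v_n,\0)]
\]
exist almost surely. On each level, the increments of $\widetilde H^\mu$, and those of $-H^\mu$, form a line of mean $\mu$.
\item Let $X^1,\dots,X^N$ be independent lines of means $1<\mu_1<\dots<\mu_N$. The increment sequences $(\widetilde H^{\mu_i}(k,0)-\widetilde H^{\mu_i}(k-1,0))_{k\in\ZZ}$, $1\leq i\leq N$, have the joint law of
\begin{equation}
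\label{eq:multiline}
I^1=X^1,\qquad I^i=\sD(\cdots\sD(\sD(X^i,X^{i-1}),X^{i-2})\cdots,X^1).
\end{equation}
\end{enumerate}
\end{proposition}

The half-turn exchanges $H^\mu(u)$ with $\widetilde H^\mu(-u)$. The increments of $H^\mu$ on level $b$ depend only on the rows $y\geq b$, and those of $\widetilde H^\mu$ only on the rows $y<b$. We have $H^\mu(u)=\omega_u+\max\{H^\mu(u+e_1),H^\mu(u+e_2)\}$. Since $\mu>1$, the path that follows the maximum cannot stay in one row forever. Hence, for $u$ on level $0$ and $r\geq1$,
\begin{equation}
\label{eq:variational}
H^\mu(u)=\max_{v}[G(u,v)+H^\mu(v)],\qquad\widetilde H^\mu(u)=\max_{\tilde v}[\widetilde H^\mu(\tilde v)+G(\tilde v,u)],
\end{equation}
where $v\geq u$ runs over level $r$ and $\tilde v\leq u$ runs over level $-r$.

We shall use a version of the triangular array of \cite{FS20}. Start with the lines $X^1,\dots,X^N$. For $i<l$, to \emph{swap} lines $i$ and $l$, with current values $\sv$ and $\sa$ respectively, is to replace line $i$ by $\sR(\sa,\sv)$ and line $l$ by $\sD(\sa,\sv)$. For $i=1,\dots,N-1$ in turn, perform round $i$: swap line $i$ with lines $i+1,\dots,N$ in this order. Let $V^{il}$ be the state process of the swap of $i$ and $l$, and let $Y^i$ be the final value of line $i$.

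\begin{lemma}
\label{lem:array}
\leavevmode
\begin{enumerate}
\item After $i-1$ rounds, line $i$ equals $I^i$. In particular, $Y^N=I^N$.
\item The variables $V_0^{il}$ $(i<l)$, $Y^i_k$ $(k\leq0)$ and $X^i_k$ $(k\geq1)$ are all independent. Each $Y^i$ is a line of mean $\mu_i$, and $V_0^{il}$ is exponential with rate $1/\mu_i-1/\mu_l$.
\item For $x\geq0$,
\[
\sum_{k=1}^xI^i_k\geq\sum_{k=1}^xX^i_k-\sum_{l<i}V_0^{li},\qquad\sum_{k=1}^xI^i_{1-k}\leq\sum_{k=1}^xY^i_{1-k}+\sum_{l>i}V_0^{il}.
\]
\item For each $m$, the families $\{I^i_k:i\leq m,\ k\geq1\}$ and $\{I^i_k:i>m,\ k\leq0\}$ are independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat X^2,\dots,\hat X^N$ be lines $2,\dots,N$ after round $1$. Repeated use of Proposition \ref{prop:FS}(2) shows that $I^i=\sD(\cdots\sD(\hat X^i,\hat X^{i-1})\cdots,\hat X^2)$ for $i\geq2$. Thus (1) follows by induction.

By Proposition \ref{prop:FS}(1), after every swap the current lines at indices $k\leq0$ and the states $V_0$ created so far are independent. They are functions of $\{X^i_k\}_{k\leq0}$, and (2) follows. For (3), sum the first identity in \eqref{eq:conserve} over $k$ and over the swaps involving line $i$, and use $V\geq0$.

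In (4), the second family is a function of lines $m+1,\dots,N$ after $m$ rounds, at indices $k\leq0$. By \eqref{eq:queue}, the first is a function of $\{X^i_k\}_{k\geq1}$ and of the states $V_0$ created in those $m$ rounds. These two collections are independent.
\end{proof}

Part (4) is a form of the independence property of Busemann functions from \cite{BBS20,She23}.

\section{Outline of the proof}
\label{sec:outline}

This section is heuristic and is not used in the proofs. A geodesic of length $n$ passes through its midpoint with probability of order $n^{-2/3}$. Its position decorrelates when either the direction or the time changes by $n^{-1/3}$. So we are asking whether a process with a two-dimensional parameter hits a set of codimension two. This is like asking whether planar Brownian motion hits a point. There the answer is no, and the classical proof averages cut-off functions over dyadic scales. We follow that proof.

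\subsection{The test function}
For each scale $2^k$ we construct a function $f_k$ that is supported on an event of probability $O(2^{-k/3})$ and has $\|\nabla f_k\|_2^2=O(2^{k/3})$. It thus has bounded energy. The gradients at different scales are nearly orthogonal, so the average of $f_k$ over $\Theta(\log n)$ scales has energy $O(1/\log n)$. If a geodesic of length $n$ passes through $\0$, then a positive fraction of the $f_k$ equal $1$, and Lemma \ref{lem:cap} finishes the proof.

The function $f_k$ asks that, for every smaller scale $r$, the origin be on a \emph{near}-geodesic of length $r$, with an allowed deficit of $r^{1/3}(r/2^k)^{1/9}$. Since the allowance depends on the length of the path, the gradient bound is deterministic. Static near-optimal paths were used to control the dynamics in \cite{GH24}, and were used at many scales, with a scale-dependent allowance, in \cite{Bha26}.

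\subsection{The probability of the support}
The difficulty is to show that these allowances, taken over all scales together, raise the probability of passing through $\0$ by only a constant factor. As in \cite{CP15,BBS20}, we compare passage time increments with Busemann increments. The condition at scale $r$ then says that two random walks, with drift roughly $-r^{-1/3}$, have small maxima. Different scales give different, strongly dependent walks. The array of Lemma \ref{lem:array} expresses all of them through independent variables, and this lets us prove that the errors are summable over the scales (Proposition \ref{prop:walks}).

Finally, the comparison needs the environment to be regular at the scale in question. We measure regularity in disjoint strips. By independence, with overwhelming probability most scales are regular in every direction.

\section{Open questions}
\label{sec:open}

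\begin{question}
Does $P_n(1)\log n$ converge? Is $P_n(\tau)$ of order $\tau/\log(2+\tau n^{1/3})$ for all $n^{-1/3}\leq\tau\leq1$?
\end{question}

Our proof relies on the joint law of the Busemann process. An analogous description exists for Brownian LPP, but we do not treat that model here. For general weights, new ideas are needed. For planar first passage percolation, the static non-existence of bigeodesics has recently been announced in \cite{OAI26}. The dynamical problem, \cite[Question 1]{Bha25a}, appears to require estimates that are accurate up to a logarithm.

\begin{question}
Does Theorem \ref{thm:none} hold for planar first or last passage percolation with general continuous weights?
\end{question}

\section{Proof of Theorem \ref{thm:sharp}}
\label{sec:sharp}

Fix $M>1$ and $\kappa\in(0,1/3)$, and let $n$ be large. Let $\cA_n^M$ be the event that $\0\in\Gamma_p^q$ for some $p\leq\0\leq q$ with $|p|=|q|=n$ and with both slopes in $[M^{-1},M]$. We shall prove the following.

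\begin{proposition}
\label{prop:upper}
For all $\tau\geq n^{-1/3+\kappa}$, we have $\PP(\hit_{\cA_n^M}\leq\tau)\leq C\tau/\log n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:sharp} assuming Proposition \ref{prop:upper}]
Write $P_n(\tau)=\PP(\hit_{\cA}\leq\tau)$. Since $|\theta|+\varepsilon<1$, we have $\cA\subseteq\cA_n^M$ for some fixed $M$, which gives the upper bound. By \eqref{eq:bhatia}, $\EE e^{-\hit_{\cA}}\geq c/\log n$. So Lemma \ref{lem:cap}(2) gives $P_n(\tau)\geq1-e^{-c\tau/\log n}$.
\end{proof}

\subsection{The test functions}
For a slope $\rho\in[M^{-1},M]$ and $z=(x,y)$, define
\[
\sigma(z)=x-\rho y,\qquad d_i(z)=2^{-2i/3}|\sigma(z)|,\qquad\lambda=1+\rho^{-1/2}.
\]
Let $a_0=0$ and $a_{i+1}=2^i$ for $i\geq0$. We measure the irregularity of the environment at scale $2^i$ by
\[
\xi_i=\sup_{u\leq v}\frac{|G(u,v)-g(v-u)|}{w_i(u,v)},\qquad w_i(u,v)=2^{i/3}\bigl[(1+d_i(u)+d_i(v))^{1/4}+d_i(v-u)^{2/3}\bigr].
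\]
Here $(u,v)$ ranges over the pairs on levels $(a_i,a_{i+1})$ or $(-a_{i+1},-a_i)$. We add a superscript $\rho$ when more than one slope is in play. For fixed $\rho$, the variables $\xi_i$ depend on disjoint sets of rows and so are independent.

Define $K$ by $2^K\leq n/(2M+2)<2^{K+1}$, and let $\cK=\ZZ\cap[(1-2\kappa)K,(1-\kappa)K]$. Let $L$ be a large constant, depending only on $M$ and $\kappa$. For $k\in\cK$, put
\[
J=\lfloor4k/5\rfloor,\qquad b_j=2^{k/3-4j/9},\qquad R_j=L2^{j/100}.
\]
For $p\leq\0\leq q$, let
\[
\Delta(p,q)=G(p,q)-G(p,\0)-G(\0,q)\geq0.
\]
For $0\leq j\leq J$, let $\Gap_j$ be the minimum of $\Delta(p,q)$ over $p$ on level $-2^{k-j}$ and $q$ on level $2^{k-j}$ with $d_{k-j}(p),d_{k-j}(q)\leq R_j^3$. Since $R_j^3=o(2^{(k-j)/3})$, such points satisfy $p\leq\0\leq q$ and $|q-p|\leq C2^{k-j}$. Let $\Theta_k$ be a $2^{-k/3}$-net of $[M^{-1},M]$ with at most $C2^{k/3}$ points, and define
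\[
F_k^\rho=\max\Bigl\{\max_{0\leq j\leq J}\frac{\Gap_j}{b_j},\ \max_{0\leq j\leq k}\frac{\xi_{k-j}}{R_j}\Bigr\},\qquad F_k=\min_{\rho\in\Theta_k}F_k^\rho,\qquad f_k=\chi(F_k).
\]
We take $\Lambda=[-n,n]^2\cap\ZZ^2$. Let $\cA_n^\uparrow$ be the part of $\cA_n^M$ on which a geodesic as in its definition enters $\0$ from $-e_2$. The three estimates we need are as follows. In each, $L$ is large and then $n$ is large.

\begin{proposition}
\label{prop:gradient}
Almost surely, $\|\nabla f_k\|_{9/4}\leq C2^{k/9}$ and $\|\nabla f_k\|_{9/5}\leq C2^{2k/9}$.
\end{proposition}

\begin{proposition}
\label{prop:cover}
There is an event $\Bad$ with $\PP(\Bad)\leq n^{-10}$ such that, on $\cA_n^\uparrow\setminus\Bad$, we have $f_k=1$ for at least $\kappa K/3$ indices $k\in\cK$.
\end{proposition}

\begin{proposition}
\label{prop:support}
For $k\in\cK$, we have $\PP(F_k\leq2)\leq C_L2^{-k/3}$, where $C_L$ may depend on $L$.
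\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:upper} assuming Propositions \ref{prop:gradient}, \ref{prop:cover}, \ref{prop:support}]
Fix $L$ and absorb it into the constants. By the symmetry that exchanges the two coordinates, it is enough to consider $\cA_n^\uparrow$. Let $f=\frac{3}{\kappa K}\sum_{k\in\cK}f_k$. Both $f_k$ and $\nabla f_k$ vanish almost surely on $\{F_k>2\}$. So for $i\leq k$ in $\cK$, H\"older's inequality gives
\[
\EE|\nabla f_k\cdot\nabla f_i|\leq C2^{k/9}2^{2i/9}\,\PP(F_k\leq2)\leq C2^{-2(k-i)/9}.
\]
Summing and using \eqref{eq:poincare}, we get $\cE(f)\leq C/K$. Also,
\[
\EE f^2\leq C2^{-(1-2\kappa)K/3}\leq C\tau/\log n.
\]
The function $f+\ind_{\Bad}$ is at least $1$ on $\cA_n^\uparrow$, and $\cE(\ind_{\Bad})\leq Cn^{-8}$ by \eqref{eq:poincare}. Now apply Lemma \ref{lem:cap}(1).
\end{proof}

\subsection{The gradient: proof of Proposition \ref{prop:gradient}}
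Let $\zeta\in\{4/9,5/9\}$, and measure changes of the weights in the $\ell^{1/(1-\zeta)}$ norm. A path counted by $G(u,v)$ has $|v-u|$ vertices, so $G(u,v)$ is Lipschitz with constant $|v-u|^\zeta$. Hence $\Gap_j/b_j$ has Lipschitz constant at most
\[
C2^{\zeta(k-j)-k/3+4j/9}\leq C2^{(\zeta-1/3)k}.
\]
For the pairs appearing in $\xi_i$, we have $2^{i-1}\leq|v-u|\leq C(2^i+|\sigma(v-u)|)$, and so
\[
w_i(u,v)\geq c2^{i/3}(2^{-i}|v-u|)^{2/3}.
\]
Since $\zeta\leq2/3$, the Lipschitz constant of $\xi_i$ is at most $C2^{(\zeta-1/3)i}$. Suprema, infima and composition with $\chi$ do not increase Lipschitz constants. By duality, $\|\nabla f_k\|_{1/\zeta}\leq C2^{(\zeta-1/3)k}$ wherever the gradient exists. \qed

\subsection{Passage times in a regular environment}
Until further notice, constants do not depend on $\rho$ or $L$.

\begin{lemma}
\label{lem:tails}
We have $\PP(\xi_i>s)\leq Ce^{-cs}$ for all $i$ and $s$. If $|\rho-\rho'|\leq2^{-i/3}$, then $\xi_i^{\rho'}\leq4\xi_i^\rho$.
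\end{lemma}
\begin{proof}
Passing from $\rho$ to $\rho'$ changes each $d_i$ in $w_i$ by at most $1$, which gives the second claim. For the first, assume $s\geq1$.

Suppose $i$ is large, and consider the pairs for which $v-u$ has slope in $[(2M)^{-1},2M]$. Cut the levels into segments of length $2^{2i/3}$. Pairs of segments can be indexed by $(a,b)\in\ZZ^2$ so that $w_i\geq c2^{i/3}(1+|a|^{1/4}+|b|^{2/3})$ on the pair $(a,b)$. The horizontal version of Proposition \ref{prop:segments} and a sum over $(a,b)$ give the bound $Ce^{-cs}$.

For all other pairs, $|\sigma(v-u)|\geq c|v-u|$, and so $w_i\geq c(|v-u|^{5/9}+|\sigma(u)|^{1/4})$. This last bound also holds for every pair when $i$ is bounded. It implies
\[
w_i(u,v)\geq c|v-u|^{1/2}\bigl(|v-u|^{1/18}+|\sigma(u)|^{1/40}\bigr).
\]
Lemma \ref{lem:uniform} and a sum over $u,v$ again give $Ce^{-cs}$.
\end{proof}

For $z=(x,y)\in\RR_+^2$, let $\Phi(z)=\rho^{-1/2}(\sqrt x-\sqrt{\rho y})^2$. This function is convex and homogeneous of degree one, hence subadditive. The sum
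\begin{equation}
\label{eq:linear}
\bar g(z)=g(z)+\Phi(z)=\lambda\sigma(z)+g(\rho,1)y
\end{equation}
is linear. With $\nu=\rho^{-3/2}/4$, we have
\begin{equation}
\label{eq:Phi}
|\sigma(z)|\leq C\bigl(\sqrt{y\Phi(z)}+\Phi(z)\bigr),\qquad\Phi(z)=(1+o(1))\,\nu\sigma(z)^2/y\quad\text{as }\sigma(z)/y\to0.
\end{equation}
Fix $\eta=10^{-4}$.

\begin{lemma}
\label{lem:compose}
There is $C_0\geq1$ with the following property. Let $k\geq1$, $r=2^k$, $R\geq1$ and $A=C_0R^3$, and suppose that $\xi_i\leq R2^{(k-i)/12}$ for $0\leq i\leq k$. Then for $u$ on level $0$ and $v\geq u$ on level $r$,
\begin{equation}
\label{eq:regular}
|G(u,v)-g(v-u)|\leq3\eta\,\Phi(v-u)+r^{1/3}(A+d_k(u)).
\end{equation}
If $u=\0$ and the geodesic for $G(\0,v)$ crosses level $r/2$ at $z$, then
\begin{equation}
\label{eq:midpoint}
\Phi(z)+\Phi(v-z)\leq(1+5\eta)\Phi(v)+Ar^{1/3}.
\end{equation}
The images of these statements under the half-turn also hold.
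\end{lemma}
\begin{proof}
Take $u=z_0\leq\dots\leq z_{k+1}=v$ with $z_i$ on level $a_i$. Let $S=\sum_i\Phi(z_{i+1}-z_i)$ and $s=S/r^{1/3}$. By \eqref{eq:Phi} and subadditivity,
\[
d_k(z_i)\leq d_k(u)+C(1+s),\qquad|\sigma(z_{i+1}-z_i)|\leq C(\sqrt{2^iS}+S).
\]
Inserting these in the definition of $w_i$ gives
\[
w_i(z_i,z_{i+1})\leq Cr^{1/3}2^{-(k-i)/9}(1+d_k(u)+s)^{2/3}.
\]
Multiply by $\xi_i$, sum over $i$, and apply Young's inequality. Since $1/9>1/12$, we obtain
\begin{equation}
\label{eq:chain}
\Bigl|\sum_iG(z_i,z_{i+1})-\bar g(v-u)+S\Bigr|\leq CRr^{1/3}(1+d_k(u)+s)^{2/3}\leq\eta S+r^{1/3}(d_k(u)+CR^3).
\end{equation}
Take the $z_i$ to be the crossing points of the geodesic. As $S\geq\Phi(v-u)$, this gives the upper bound on $G$ in \eqref{eq:regular}.

Next take the $z_i$ on the segment from $u$ to $v$, rounded to the left. Changing $x$ by at most $1$ changes $\sqrt\Phi$ by at most $C$, so now $S\leq(1+\eta)\Phi(v-u)+Ck$. This gives the lower bound on $G$.

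Finally, let $u=\0$ and compare this lower bound with \eqref{eq:chain} for the geodesic. We find $(1-\eta)S\leq(1+3\eta)\Phi(v)+CR^3r^{1/3}$, and \eqref{eq:midpoint} follows by subadditivity. The hypothesis is invariant under the half-turn, which gives the last claim.
\end{proof}

\subsection{Most scales are good: proof of Proposition \ref{prop:cover}}
Call $k\in\cK$ \emph{good} for $\rho$ if $\xi_i^\rho\leq\frac L42^{|k-i|/100}$ for all $0\leq i\leq K$. The number of indices that are not good is at most $\sum_{i=0}^Km_i$, where
\[
m_i=\ind\{\xi_i>L/4\}\bigl(1+200\log_2(4\xi_i/L)\bigr).
\]
The $m_i$ are independent, and by Lemma \ref{lem:tails} we have $\EE e^{40m_i/\kappa}\leq2$ once $L$ is large. Hence
\[
\PP\Bigl(\sum_im_i\geq\kappa K/2\Bigr)\leq2^{K+1}e^{-20K}.
\]
Let $\Bad$ be the event that this happens for some $\rho\in\Theta_K$, or that one of the geodesics $\Gamma_p^q$ in the definition of $\cA_n^M$ leaves the $n^{2/3}\log n$-neighbourhood of the segment from $p$ to $q$. By Proposition \ref{prop:tf}, $\PP(\Bad)\leq n^{-10}$.

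Work on $\cA_n^\uparrow\setminus\Bad$. Let $\Gamma_p^q$ be a geodesic that crosses level $0$ at $\0$, and let $p_i,q_i$ be its crossing points on levels $-2^i,2^i$, for $i\leq K$. Then $\Delta(p_i,q_i)=0$. Choose $\rho\in\Theta_K$ closest to the slope of $q-p$. Since the geodesic passes through $\0$, we have $d_K(p_K),d_K(q_K)\leq CK$. At least $\kappa K/3$ indices are good for $\rho$. Let $k$ be one of them; we show that $F_k\leq1$.

Put $R(i)=L2^{|k-i|/100}$. We claim that for $k/5\leq i\leq K$,
\begin{equation}
\label{eq:windows}
d_i(q_i)\leq CK(5/6)^{K-i}+CR(i)^{3/2}.
\end{equation}
In this range $i\geq K/15$ and $|k-i|\leq4i$. So both $R(i)^3$ and the right side of \eqref{eq:windows} are $o(2^{i/3})$.

We argue by downward induction. Let $r=2^i$, $s=\sigma(q_{i+1})$ and $s_1=\sigma(q_i)$. The induction hypothesis gives $s=o(r)$. Since $k$ is good, Lemma \ref{lem:compose} applies at scale $2^{i+1}$ with $R=R(i)$. The right side of \eqref{eq:midpoint}, with $v=q_{i+1}$, is $o(r)$. So $s_1=o(r)$ as well, and the quadratic approximation in \eqref{eq:Phi} turns \eqref{eq:midpoint} into
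\[
s_1^2+(s-s_1)^2\leq(1+6\eta)s^2/2+CR(i)^3r^{4/3}.
\]
Equivalently, $(2s_1-s)^2\leq6\eta s^2+CR(i)^3r^{4/3}$. As $2^{2/3}(1+\sqrt{6\eta})/2<5/6$, we get
\[
d_i(q_i)\leq\tfrac56d_{i+1}(q_{i+1})+CR(i)^{3/2}.
\]
Iterating this recursion from $K$ yields \eqref{eq:windows}, because $\frac56\cdot2^{3/200}<1$. The same bound holds for $p_i$.

Now choose $\rho'\in\Theta_k$ with $|\rho-\rho'|\leq2^{-k/3}$. For $j\leq J$ we have $K-(k-j)\geq\kappa K$. So by \eqref{eq:windows}, both $d^{\rho'}_{k-j}(p_{k-j})$ and $d^{\rho'}_{k-j}(q_{k-j})$ are at most $2+CR_j^{3/2}$. This is at most $R_j^3$ if $L$ is large, and therefore $\Gap_j=0$ for the slope $\rho'$. By Lemma \ref{lem:tails}, $\xi^{\rho'}_{k-j}\leq R_j$ for all $j\leq k$. Thus $F_k^{\rho'}\leq1$. \qed

\subsection{Comparison with Busemann functions}
For $0<\delta\leq M^{-1/2}/2$, define
\[
Q^+(\delta)=\sup_{x\geq0}\bigl[H^{\lambda+\delta}(x,0)+\widetilde H^{\lambda-\delta}(x,0)\bigr],\qquad Q^-(\delta)=\sup_{x\leq0}\bigl[H^{\lambda-\delta}(x,0)+\widetilde H^{\lambda+\delta}(x,0)\bigr].
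\]
Each is the maximum of a random walk whose steps are differences of independent exponentials of means $\lambda-\delta$ and $\lambda+\delta$. Its law is that of the M/M/1 waiting time:
\[
\PP(Q^\pm(\delta)>s)=\tfrac{\lambda-\delta}{\lambda+\delta}\exp\bigl(-\tfrac{2\delta}{\lambda^2-\delta^2}s\bigr),\qquad s\geq0.
\]
In particular,
\begin{equation}
\label{eq:MM1}
\PP(Q^\pm(\delta)=0)\leq C\delta,\qquad\PP(0<Q^\pm(\delta)\leq s)\leq C\delta s.
\end{equation}

Let $r=2^k$ and $v_0=(\lfloor\rho r\rfloor,r)$. Let $\cB(k,A,\delta)$ be the event that, for $\mu=\lambda\pm\delta$ and all $v$ on level $r$, both
\[
|H^\mu(v)-H^\mu(v_0)+\mu\sigma(v)|\quad\text{and}\quad|\widetilde H^\mu(-v)-\widetilde H^\mu(-v_0)+\mu\sigma(v)|
\]
are at most $r^{1/3}(A+d_k(v))$. This event is independent of the rows $-r\leq y<r$. It asks that certain centred random walks stay within $Ar^{1/3}+|x|r^{-1/3}$ of zero at each step $x$, up to rounding. The exponential martingale with parameter $cr^{-1/3}$ gives
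\begin{equation}
\label{eq:boundary}
\PP(\cB(k,A,\delta)^c)\leq Ce^{-cA}.
\end{equation}

\begin{lemma}
\label{lem:compare}
There are constants $C_1\geq1$ and $\delta_*\in(0,M^{-1/2}/2]$ with the following property. Let $r=2^k$, $A\geq1$ and $\delta=C_1Ar^{-1/3}\leq\delta_*$. Suppose that \eqref{eq:regular} and its image under the half-turn hold, and that $\cB(k,A,\delta)$ occurs. Then $Q^\pm(\delta)\leq\Delta(p,q)$ for all $p\leq\0\leq q$ on levels $-r$ and $r$ with $d_k(p),d_k(q)\leq A$.
\end{lemma}
\begin{proof}
By the half-turn, it suffices to treat $Q^+$. Write $H=H^{\lambda+\delta}$, $\widetilde H=\widetilde H^{\lambda-\delta}$, $D=C_1A$ and $m=D^2/(4\nu)$. Let $u=(x,0)$ with $x=ar^{2/3}\geq0$. For $v\geq u$ on level $r$, write $\sigma(v)=(a+s)r^{2/3}$ and $\varphi(s)=r^{-1/3}\Phi(v-u)$, and put
\[
\Psi(u,v)=r^{-1/3}\bigl[G(u,v)+H(v)+\lambda x-H(v_0)-g(\rho,1)r\bigr].
\]
By \eqref{eq:linear}, \eqref{eq:regular} and the definition of $\cB$,
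\[
|\Psi(u,v)+D(a+s)+\varphi(s)|\leq3\eta\varphi(s)+2A+a+|a+s|.
\]
If $\delta_*$ is small, then $\varphi(s)$ is within a factor $1\pm\eta$ of $\nu s^2$ for $|s|\leq2D/\nu$. For larger $|s|$, convexity gives $\varphi(s)\geq2(1-\eta)D|s|$. So if $C_1$ is large, we have the following three bounds:
\begin{enumerate}
\item[(i)] $\max_v\Psi(\0,v)\geq0.9m$, by taking $s$ as close as possible to $-D/(2\nu)$;
\item[(ii)] $\Psi(u,v)\leq1.1m-(D-2)a$ for all $v$, by maximising over $s$;
\item[(iii)] $\Psi(u,v)\leq(D+3)A+a\leq0.1m+a$ whenever $\sigma(v)\geq-Ar^{2/3}$.
\end{enumerate}
For $\tilde v\leq u$ on level $-r$, define
\[
\widetilde\Psi(u,\tilde v)=r^{-1/3}\bigl[\widetilde H(\tilde v)+G(\tilde v,u)-\lambda x-\widetilde H(-v_0)-g(\rho,1)r\bigr].
\]
The same computation, with $\sigma(\tilde v)=(a+s)r^{2/3}$ and $\varphi(-s)$ in place of $\varphi(s)$, shows that $\widetilde\Psi$ also satisfies (i)--(iii).

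By \eqref{eq:variational}, $H(u)+\widetilde H(u)$ equals $r^{1/3}(\max_v\Psi+\max_{\tilde v}\widetilde\Psi)$ plus a term that does not depend on $u$. It vanishes at $u=\0$. Suppose that $H(u)+\widetilde H(u)\geq0$, and let $v,\tilde v$ be the maximisers. Then $\Psi+\widetilde\Psi\geq1.8m$ by (i). By (ii) and (iii), this forces $\sigma(v),\sigma(\tilde v)<-Ar^{2/3}$, and hence $v\leq q$ and $\tilde v\leq p$. Now \eqref{eq:variational} and \eqref{eq:cross} give
\begin{align*}
H(u)&\leq G(u,v)-G(\0,v)\leq G(u,q)-G(\0,q),\\
\widetilde H(u)&\leq G(\tilde v,u)-G(\tilde v,\0)\leq G(p,u)-G(p,\0).
\end{align*}
Adding these and using $G(p,u)+G(u,q)\leq G(p,q)$, we get $H(u)+\widetilde H(u)\leq\Delta(p,q)$.
\end{proof}

\subsection{A multiscale estimate for the Busemann process}
Put $\alpha=\frac13+\frac3{100}$ and $\beta=\frac49$. By \eqref{eq:MM1}, the probability that $Q^+(\delta_0)=0$ is $O(\delta_0)$. The next proposition shows that a much weaker requirement, imposed at all scales at once, is just as unlikely.

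\begin{proposition}
\label{prop:walks}
Fix $B\geq1$. Let $J\geq0$ and $\delta_j=\delta_02^{\alpha j}$, with $\delta_J\leq\delta_*$. Let $h_0,\dots,h_J>0$ satisfy $h_j\leq B\delta_0^{-1}2^{-\beta j}$ and $h_J\leq B2^{-J/36}$. Then, for a constant $C_B$ depending only on $B$ and $M$,
\[
\PP\bigl(Q^+(\delta_j)\leq h_j\text{ and }Q^-(\delta_j)\leq h_j\text{ for all }0\leq j\leq J\bigr)\leq C_B\delta_0^2.
\]
\end{proposition}
\begin{proof}
Constants in this proof may depend on $B$. On level $0$, the families $H$ and $\widetilde H$ are independent. Apply Lemma \ref{lem:array}(4) to each of them, using the half-turn for $H$. It shows that $(Q^+(\delta_j))_j$ and $(Q^-(\delta_j))_j$ are independent. These two vectors have the same law. So, writing $Q_j=Q^+(\delta_j)$, it suffices to prove that
\[
\PP(Q_j\leq h_j\text{ for all }j)\leq C\delta_0.
\]
By considering the largest $j$ with $Q_j>0$, we see that this event is contained in $\{Q_0=0\}\cup\bigcup_{j=0}^J\cD_j$, where
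\[
\cD_j=\{Q_i\leq h_i\text{ for all }i<j\}\cap\{0<Q_j\leq h_j\}\cap\{Q_{j+1}=0\}.
\]
For $j=J$ the last condition is omitted. In view of \eqref{eq:MM1}, it is enough to show that
\begin{equation}
\label{eq:Dj}
\PP(\cD_j)\leq C\delta_02^{-j/72}.
\end{equation}
Let $\varsigma=\alpha/\beta<1$, and fix an integer $m$ with $\alpha\varsigma^m\leq1/72$. Put $i_l=\lceil\varsigma^lj\rceil$ for $0\leq l\leq m$. For bounded $j$, \eqref{eq:Dj} follows from \eqref{eq:MM1}. So we may assume that $j=i_0>i_1>\dots>i_m$.

\emph{Step 1: independent variables.} We keep only the indices $i_m,\dots,i_0$, together with $j+1$ if $j<J$. Realise the increments of the functions $\widetilde H^{\lambda-\delta_i}$ by one array as in Section \ref{sec:queues}. Realise the reflected increments of the functions $H^{\lambda+\delta_i}$ by a second, independent array. Label lines by the index $i$. Let $X^i$ be the initial lines of the first array and $Y^i$ the final lines of the second, and set
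\[
t_i=\sup_{x\geq0}\sum_{k=1}^x(X^i_k-Y^i_{1-k}).
\]
Then $t_i$ has the law of $Q_i$. Let $Z_i$ be the sum of the states $V_0$ of all swaps, in either array, between $i$ and a larger index. A larger index has a smaller mean in the first array and a larger mean in the second. So Lemma \ref{lem:array}(3) gives
\begin{equation}
\label{eq:Qt}
Q_i\geq t_i-Z_i.
\end{equation}
By Lemma \ref{lem:array}(2), the half-lines $(X^i_k,Y^i_{1-k})_{k\geq1}$ and all the states $V_0$ are independent. Each state appears in exactly one $Z_i$.

\emph{Step 2: the indices $i_1,\dots,i_m$.} For $1\leq l\leq m$, the variable $Z_{i_l}$ is a sum of at most $2m+2$ exponentials with rates at least $c\delta_{i_{l-1}}$. Also,
\[
h_{i_l}\leq B\delta_0^{-1}2^{-\alpha\varsigma^{l-1}j}\leq C/\delta_{i_{l-1}}.
\]
Therefore \eqref{eq:MM1} gives
\begin{equation}
\label{eq:coarse}
\PP(t_{i_l}-Z_{i_l}\leq h_{i_l})\leq C\delta_{i_l}(1+h_{i_l}+\EE Z_{i_l})\leq C\delta_{i_l}/\delta_{i_{l-1}}.
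\end{equation}

\emph{Step 3: the indices $j$ and $j+1$.} Suppose $j<J$. Then $Q_{j+1}=t_{j+1}$. Let $V$ and $V'$ be the states at $0$ of the swaps of $j$ with $j+1$ in the two arrays.

In the first array, this swap has $\sa=X^j$ and $\sv=X^{j+1}$, and $\sd$ is the increment sequence of $\widetilde H^{\lambda-\delta_j}$. Solve the recursion \eqref{eq:queue} forwards from $V_0=V$ and use \eqref{eq:conserve}. For $x\geq1$ this gives
\[
\widetilde H^{\lambda-\delta_j}(x,0)=\max\Bigl\{\sum_{k=1}^xX^{j+1}_k,\ U_x-V\Bigr\},
\]
where $U_x$ is a function of $(X^j_k,X^{j+1}_k)_{k\geq1}$.

In the second array, this swap is the last one. It has $\sr=Y^j$ and $\sd=Y^{j+1}$, and $\sv$ is the reflected increment sequence of $H^{\lambda+\delta_j}$. Solving the last recursion in \eqref{eq:conserve} backwards from $V_0=V'$ gives
\[
H^{\lambda+\delta_j}(x,0)=\max\Bigl\{-\sum_{k=1}^xY^{j+1}_{1-k},\ U'_x-V'\Bigr\},
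\]
where $U'_x$ is a function of $(Y^j_k,Y^{j+1}_k)_{k\leq0}$. Adding the two displays and maximising over $x$, we obtain
\[
Q_j=\max\{t_{j+1},\ W_1-V,\ W_2-V',\ W_3-V-V'\},
\]
where $W_1,W_2,W_3$ are functions of the half-lines with indices $j$ and $j+1$.

Conditionally on these half-lines, $V$ and $V'$ are independent with densities at most $C\delta_j$. On the event $\{Q_{j+1}=0<Q_j\leq h_j\}$, one of the last three terms in the maximum lies in $(0,h_j]$. Hence
\[
\PP(Q_{j+1}=0<Q_j\leq h_j)\leq C\delta_jh_j\,\PP(t_{j+1}=0)\leq C\delta_j2^{-(\beta-\alpha)j}\leq C\delta_j2^{-j/36}.
\]
If $j=J$, then $Q_J=t_J$, and \eqref{eq:MM1} gives the same bound: $\PP(0<Q_J\leq h_J)\leq C\delta_J2^{-J/36}$.

\emph{Step 4: conclusion.} The event of Step 3 and the $m$ events in \eqref{eq:coarse} depend on disjoint sets of the independent variables from Step 1. By \eqref{eq:Qt}, they all occur on $\cD_j$. Thus
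\[
\PP(\cD_j)\leq C\delta_j2^{-j/36}\prod_{l=1}^m\frac{\delta_{i_l}}{\delta_{i_{l-1}}}=C\delta_{i_m}2^{-j/36}\leq C\delta_02^{-j/72},
\]
which is \eqref{eq:Dj}.
\end{proof}

\subsection{The support: proof of Proposition \ref{prop:support}}
Since $|\Theta_k|\leq C2^{k/3}$, it suffices to show that $\PP(F_k^\rho\leq2)\leq C_L2^{-2k/3}$ for each $\rho$. For $0\leq j\leq J$, let
\[
A_j=C_0(2R_j)^3,\qquad\delta_j=C_1A_j2^{-(k-j)/3},\qquad\cB_j=\cB(k-j,A_j,\delta_j).
\]
Then $\delta_j=\delta_02^{\alpha j}$ with $\delta_0=8C_0C_1L^32^{-k/3}$. Since $4\alpha/5<1/3$, we have $\delta_J\leq\delta_*$ for large $n$. With $B=16C_0C_1L^3$, we also have
\[
2b_j=B\delta_0^{-1}2^{-\beta j},\qquad2b_J\leq B2^{-J/36}.
\]
Hence, for each $0\leq m\leq J$, Proposition \ref{prop:walks} applies to the shifted sequences $(\delta_{m+j})_j$ and $(2b_{m+j})_j$, with this same $B$.

Let $\cG_m$ be the event that $\Gap_j\leq2b_j$ for $m\leq j\leq J$ and $\xi_{k-j}\leq2R_j$ for $m\leq j\leq k$. Then $\{F_k^\rho\leq2\}=\cG_0\subseteq\cG_1\subseteq\cdots$. The event $\cG_j$ depends only on the rows $-2^{k-j}\leq y<2^{k-j}$, so it is independent of $\cB_j$.

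On $\cG_j$, Lemma \ref{lem:compose} applies at scale $2^{k-j}$ with $R=2R_j$. So on $\cG_j\cap\cB_j$, Lemma \ref{lem:compare} gives $Q^\pm(\delta_j)\leq\Gap_j\leq2b_j$. By Proposition \ref{prop:walks} and \eqref{eq:boundary},
\[
\PP(\cG_m)\leq C_B\delta_m^2+\sum_{j=m}^J\PP(\cG_j\cap\cB_j^c)\leq C_B\delta_m^2+\sum_{j=m}^JCe^{-cA_j}\,\PP(\cG_j).
\]
Let $\Pi=\max_m\PP(\cG_m)/\delta_m^2$. Dividing by $\delta_m^2$, we get
\[
\Pi\leq C_B+\Pi\sum_{j\geq0}Ce^{-cA_j}2^{2\alpha j}.
\]
Here $C$ and $c$ do not depend on $L$, so the sum is at most $1/2$ when $L$ is large. Thus $\Pi\leq2C_B$, and $\PP(\cG_0)\leq2C_B\delta_0^2\leq C_L2^{-2k/3}$. \qed

This completes the proofs of Proposition \ref{prop:upper} and Theorem \ref{thm:sharp}.

\section{Proof of Theorem \ref{thm:none}}
\label{sec:none}

Proposition \ref{prop:upper} rules out bigeodesics that stay away from the axes. It remains to show that every bigeodesic has a direction, and to treat the axial directions. For Brownian LPP, the corresponding statements were proved in \cite{Bha25b}.

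Let $\cU_n$ be the event that
\[
|T_u^v-g(v-u)|\leq(1+|v-u|)^{1/2}\log^2n\quad\text{for all }u\leq v\text{ in }[-n,n]^2.
\]
By Lemma \ref{lem:uniform}, $\PP(\cU_n^c)\leq Cn^4e^{-c\log^2n}$. Apply Lemma \ref{lem:cap}(1) to the indicator of $\cU_n^c$, and use \eqref{eq:poincare} and the Borel--Cantelli lemma. We find that almost surely, for all large $n$, the event $\cU_n$ holds at every $t\in[0,1]$. We work on this almost sure event. On $\cU_n$, if $z\in\Gamma_p^q$ with $p,q\in[-n,n]^2$, then
\begin{equation}
\label{eq:defect}
g(q-p)-g(z-p)-g(q-z)\leq C\sqrt n\log^2n.
\end{equation}

\subsection{Directedness at all times}
The following is Newman's argument \cite{New95}.

\begin{lemma}
\label{lem:directed}
Almost surely, for every $t\in[0,1]$ and every bigeodesic $(\gamma_n)_{n\in\ZZ}$ at time $t$ with $\gamma_0=\0$, the limits of $\gamma_n/n$ as $n\to\infty$ and as $n\to-\infty$ exist and are equal.
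\end{lemma}
\begin{proof}
For $a,b\in\RR_+^2$ with $a+b\neq\0$, we have
\[
g(a+b)-g(a)-g(b)=\frac{2(\sqrt{a_1b_2}-\sqrt{a_2b_1})^2}{\sqrt{(a_1+b_1)(a_2+b_2)}+\sqrt{a_1a_2}+\sqrt{b_1b_2}}\geq\frac{(a_1b_2-a_2b_1)^2}{|a+b|^3},
\]
where $0/0$ is read as $0$. Apply this and \eqref{eq:defect} to $(p,z,q)=(\0,\gamma_m,\gamma_n)$ with $n/2\leq m\leq n$. We get $|\gamma_m/m-\gamma_n/n|\leq Cn^{-1/4}\log n$. This is summable over dyadic $n$, so $\gamma_n/n$ converges as $n\to\infty$. The choice $(p,z,q)=(\gamma_{-n},\0,\gamma_n)$ gives $|\gamma_{-n}+\gamma_n|/n\to0$.
\end{proof}

\subsection{The axial directions}
For $x,y\geq0$, let
\[
Z(x,y)=T_{-e_2}^{(x,y)}-T_{\0}^{(x,y)}.
\]
By the path switching argument behind \eqref{eq:cross}, $Z$ is non-decreasing in $x$ and non-increasing in $y$. Also $Z(x,y)\geq\omega_{-e_2}$, with equality exactly when the geodesic from $-e_2$ to $(x,y)$ starts with a vertical step.

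\begin{lemma}
\label{lem:smallball}
For $1\leq y\leq x$ and $b\geq1$, we have $\PP(Z(x,y)\leq b)\leq Cb\sqrt{y/x}$.
\end{lemma}
\begin{proof}
Let $N=\lceil b^2\rceil$. We may assume that $N\leq x$. With $q=(x,y)$ and $0\leq k\leq x$, put
\[
Z_k=T_{(k,-1)}^q-T_{(k,0)}^q,\qquad U_k=T_{(k,-1)}^q+\sum_{0\leq l<k}\omega_{(l,-1)}.
\]
The variable $Z_k$ has the law of $Z(x-k,y)$, so $\PP(Z_k\leq b)\geq\PP(Z(x,y)\leq b)$. The sequence $U_k$ is non-increasing, and $\EE[U_0-U_x]\leq C\sqrt{xy}$ by Lemma \ref{lem:uniform}. Consider the path from $(k-N,-1)$ that steps up and then follows row $0$ to $(k,0)$. It shows that
\[
U_{k-N}-U_k\geq\sum_{k-N\leq l<k}(\omega_{(l,0)}-\omega_{(l,-1)})-Z_k.
\]
The sum is independent of $Z_k$, and exceeds $2b$ with probability at least $c$. Thus $\EE[U_{k-N}-U_k]\geq cb\,\PP(Z(x,y)\leq b)$. Summing over $k=N,2N,\dots,\lfloor x/N\rfloor N$ proves the lemma.
\end{proof}

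\begin{proposition}
\label{prop:axial}
Almost surely, at no time $t\in[0,1]$ is there a semi-infinite geodesic with asymptotic direction $e_1$ whose first step is from $-e_2$ to $\0$.
\end{proposition}
\begin{proof}
Suppose that $\gamma$ is such a geodesic at time $t$, and that it first meets the column $x=2^m$ at height $h_m$. Then $2^{-m}h_m\to0$. Put $y_m=\lceil2^{m/50}\rceil$.

We first show that $h_m\leq y_m$ infinitely often. Apply \eqref{eq:defect} to the points $\0$, $(2^m,h_m)$ and $(2^{m+1},h_{m+1})$. For large $m$, it gives
\[
\sqrt{2h_{m+1}}-\sqrt{h_m}-\sqrt{h_{m+1}-h_m}\leq Cm^2.
\]
If $h_{m+1}>0$, the left side is at least $c(2h_m-h_{m+1})^2h_{m+1}^{-3/2}$, and so
\[
|2h_m/h_{m+1}-1|\leq Cm\,h_{m+1}^{-1/4}.
\]
If $h_m>y_m$ for all large $m$, these errors are summable. Then $2^{-m}h_m$ has a positive limit, which is a contradiction.

Now take a large $m$ with $h_m\leq y=y_m$. Let $l=\lfloor2^{m/4}\rfloor$ and $x_i=l^i$ for $1\leq i\leq4$. For $i=1,2,3$, set
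\[
q_i=(x_{i+1},y),\qquad\Delta_i=T_{(x_i+1,-1)}^{q_i}-T_{(x_i+1,0)}^{q_i},\qquad b_i=y\sqrt{x_i}.
\]
The path $\gamma$ meets the column $x_{i+1}$ at height at most $y$. By the monotonicity of $Z$, the geodesic from $-e_2$ to $q_i$ at time $t$ therefore starts with a vertical step. Consequently,
\[
T_{-e_2}^{(x_i,-1)}+T_{(x_i+1,-1)}^{q_i}\leq T_{-e_2}^{q_i}\leq T_{-e_2}^{(x_i,y)}+T_{(x_i+1,0)}^{q_i}.
\]
Using $\cU_{2^m}$, we conclude that at time $t$,
\[
\Delta_i\leq T_{-e_2}^{(x_i,y)}-T_{-e_2}^{(x_i,-1)}\leq C\sqrt{x_i}(\sqrt y+m^2)\leq b_i.
\]
So the static event $\cA_m'=\{\Delta_i\leq b_i\text{ for }i=1,2,3\}$ is visited during $[0,1]$ for infinitely many $m$.

To see that this has probability zero, use the test function $f=\chi(\max_i\Delta_i/b_i)$, which equals $1$ on $\cA_m'$. It satisfies $\|\nabla f\|_2^2\leq C\max_ix_{i+1}/b_i^2\leq Cl$. The $\Delta_i$ depend on disjoint sets of columns, and $\Delta_i$ has the law of $Z(x_{i+1}-x_i-1,y)$. By Lemma \ref{lem:smallball},
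\[
\PP(\Delta_i\leq2b_i\text{ for }i=1,2,3)\leq C(y^{3/2}l^{-1/2})^3.
\]
Lemma \ref{lem:cap}(1) and \eqref{eq:poincare} now give
\[
\PP(\hit_{\cA_m'}\leq1)\leq Cy^{9/2}l^{-1/2}\leq C2^{-m/30}.
\]
This is summable in $m$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:none}}
By stationarity in time and space, it suffices to rule out a non-trivial bigeodesic $\gamma$ with $\gamma_0=\0$ at a time $t\in[0,1]$. By Lemma \ref{lem:directed}, $\gamma_n/n$ converges to some $\mathbf v$ as $n\to\pm\infty$.

Suppose that $\mathbf v\notin\{e_1,e_2\}$. Then there is an integer $M$ such that $\omega^t\in\cA_n^M$ for all large $n$. For each $M$, Proposition \ref{prop:upper} and Fatou's lemma give
\[
\PP(\hit_{\cA_n^M}\leq1\text{ for all large }n)\leq\liminf_{n\to\infty}C/\log n=0.
\]
Suppose instead that $\mathbf v=e_1$. Being non-trivial, $\gamma$ has a vertical step. The part of $\gamma$ that starts with this step is excluded by one of the countably many translates of Proposition \ref{prop:axial}. The case $\mathbf v=e_2$ is symmetric. Hence $\scT=\emptyset$ almost surely. \qed

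\begin{thebibliography}{Bha25b}
\small
\bibitem[ADS24]{ADS24} D. Ahlberg, M. Deijfen and M. Sfragara. From stability to chaos in last-passage percolation. \emph{Bull. Lond. Math. Soc.} 56 (2024).
\bibitem[AHT26]{AHT26} D. Ahlberg, M. Hillairet and E. Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361.
\bibitem[BBS20]{BBS20} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).
\bibitem[BGZ21]{BGZ21} R. Basu, S. Ganguly and L. Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. \emph{Comm. Math. Phys.} 383 (2021).
\bibitem[Bha25a]{Bha25a} M. Bhatia. Near-existence of bigeodesics in dynamical exponential last passage percolation. arXiv:2504.12293.
\bibitem[Bha25b]{Bha25b} M. Bhatia. Geodesic switches and exceptional times in dynamical Brownian last passage percolation. arXiv:2510.27589.
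\bibitem[Bha26]{Bha26} M. Bhatia. Geodesic traces in dynamical Brownian last passage percolation. arXiv:2609.35103.
\bibitem[BHS22]{BHS22} R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389 (2022).
\bibitem[BL97]{BL97} S. Bobkov and M. Ledoux. Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107 (1997).
\bibitem[BSS14]{BSS14} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem[CP15]{CP15} E. Cator and L. P. R. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125 (2015).
\bibitem[DE02]{DE02} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43 (2002).
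\bibitem[FOT11]{FOT11} M. Fukushima, Y. Oshima and M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed. De Gruyter, 2011.
\bibitem[FS20]{FS20} W.-T. Fan and T. Sepp\"al\"ainen. Joint distribution of Busemann functions in the exactly solvable corner growth model. \emph{Probab. Math. Phys.} 1 (2020). arXiv:1808.09069.
\bibitem[GH24]{GH24} S. Ganguly and A. Hammond. Stability and chaos in dynamical last passage percolation. \emph{Commun. Am. Math. Soc.} 4 (2024).
\bibitem[GPS10]{GPS10} C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205 (2010).
\bibitem[HPS97]{HPS97} O. H\"aggstr\"om, Y. Peres and J. Steif. Dynamical percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
\bibitem[Joh00]{Joh00} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem[LR10]{LR10} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).
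\bibitem[New95]{New95} C. M. Newman. A surface view of first-passage percolation. \emph{Proceedings of the ICM (Z\"urich, 1994)}. Birkh\"auser, 1995.
\bibitem[OAI26]{OAI26} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, 2026, \texttt{github.com/openai/math}.
\bibitem[Ros81]{Ros81} H. Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete} 58 (1981).
\bibitem[She23]{She23} X. Shen. Independence property of the Busemann function in exactly solvable KPZ models. arXiv:2308.11347.
\bibitem[SS10]{SS10} O. Schramm and J. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171 (2010).
\end{thebibliography}
\end{document}
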